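\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\GT}{\mathbb{GT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Mid}{\mathrm{Mid}}
\newcommand{\Bot}{\mathrm{Bot}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sO}{\mathsf{O}}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Bounds for Jack Unitary Characters and Cutoff on the Unitary Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an upper bound for Jack unitary characters of large rank $N$, valid for every Jack parameter, every signature and every point of the torus. It says that, on the scale of the dimension, no character decays more slowly than the normalized trace. The exponent is asymptotically optimal.

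We give two applications. The random walk on $SU(N)$ generated by the conjugacy class of any noncentral $g$ with $|\tr g|/N$ bounded away from zero has a cutoff at time $\log N/\log(N/|\tr g|)$, and the analogous statement holds on $SU(N)/SO(N)$ and $SU(2N)/Sp(N)$. For a general Jack parameter, where there is no group, sufficiently long products in the virtual hypergroup of conjugacy classes are probability measures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $\GT_N$ be the set of signatures $\lambda=(\lambda_1\ge\dots\ge\lambda_N)\in\Z^N$, and fix $\theta>0$. The \emph{Jack character} $J_\lambda(x)$ is the Jack Laurent polynomial in $x=(x_1,\dots,x_N)$ with parameter $\theta$, scaled so that $J_\lambda(1,\dots,1)=1$. In the notation of Cuenca \cite{Cu} it is $J_\lambda(x_1,\dots,x_N;N,\theta)$. For $\theta=1$ these are the normalized irreducible characters of $U(N)$. For $\theta=\frac12,2$ they are the spherical functions of $U(N)/O(N)$ and $U(2N)/Sp(N)$.

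The limit theorems of \cite{OO,Cu} concern the regime in which boundedly many variables differ from $1$ and $\lambda$ has size $O(N)$. Harmonic analysis in rank $N$ needs more, since it involves sums over all signatures at arbitrary points. This paper estimates $J_\lambda(x)$ with no restriction on $\lambda$ or on $x\in\TT^N$, where $\TT$ is the unit circle.

\subsection{Bounds for Jack characters}

The role of the squared dimension is played by $d_\lambda=\|J_\lambda\|^{-2}$. The norm is taken for the probability measure on $\TT^N$ proportional to $\prod_{i<k}|x_i-x_k|^{2\theta}$. The first nonconstant character, for $\lambda=(1,0,\dots,0)$, is
\[
m(x)=\frac{x_1+\dots+x_N}{N},\qquad\text{and}\qquad d_{(1,0,\dots,0)}=N(1+\theta(N-1)).
\]

\begin{thm}[Theorem \ref{main} below]\label{introA}
Let $\theta,\eta>0$ and $0<\delta\le\frac12$. For all sufficiently large $N$, all $\lambda\in\GT_N$ and all $x\in\TT^N$,
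\[
|J_\lambda(x)|\le\max\{|m(x)|,\delta\}^{(1-\eta)\frac{\log d_\lambda}{2\log N}} .
\]
\end{thm}

The signature $(1,0,\dots,0)$ shows that the factor $1-\eta$ cannot be replaced by a constant larger than $1$. The point $x$ may be arbitrarily close to a scalar, and $\lambda$ may be arbitrarily large compared with $N$.

\subsection{Products of Jack characters}

For $\theta=1$, Theorem \ref{introA} determines mixing times.

\begin{thm}[case $\theta=1$ of Theorem \ref{cutoff} below]\label{introB}
Let $g_N\in SU(N)$ be noncentral, with $\liminf|\tr g_N|/N>0$, and put
\[
L_N=\frac{\log N}{\log(N/|\tr g_N|)}.
\]
Fix $\varepsilon\in(0,1)$ and consider the law of a product of $L$ independent uniformly random conjugates of $g_N$. If $L\le(1-\varepsilon)L_N$, its total variation distance from Haar measure tends to $1$. If $L\ge(1+\varepsilon)L_N$, its $L^2$ distance, and hence its total variation distance, tends to $0$.
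\end{thm}

For general $\theta$, \cite[Sec.~3.2]{Cu} describes a \emph{virtual hypergroup} of conjugacy classes, whose characters are the functions $x\mapsto J_\lambda(x)$. It is a well-known conjecture that its convolution preserves probability measures; see \cite{GM,RV}, and \cite{St} for the related conjecture on structure constants. We prove positivity for long products.

\begin{thm}[part of Theorem \ref{virtual} below]\label{introC}
Let $\theta,\varepsilon>0$, $0<\delta\le\frac12$, and let $N$ be sufficiently large. Let $x^{(1)},\dots,x^{(L)}$ lie in $\TT_0=\{x\in\TT^N:x_1\cdots x_N=1\}$ and satisfy $\prod_j\max\{|m(x^{(j)})|,\delta\}\le N^{-2-\varepsilon}$. Then there is a probability measure $\pi$ on $\TT_0$ such that
\[
J_\lambda(x^{(1)})\cdots J_\lambda(x^{(L)})=\int J_\lambda\,d\pi\qquad\text{for all }\lambda\in\GT_N.
\]
\end{thm}

\subsection{Comments about earlier work}

The use of characters to prove cutoff goes back to Diaconis and Shahshahani \cite{DS}. For symmetric groups there are now general character bounds and cutoff theorems for large families of conjugacy classes \cite{LS,BS,OTT}. Theorems \ref{introA} and \ref{introB} are their counterparts for $SU(N)$.

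For compact Lie groups, the cutoff theorems known to us concern particular walks: planar rotations (Rosenthal \cite{Ro}, Hough and Jiang \cite{HJ}), reflections (Porod \cite{Po}) and Brownian motion (M\'eliot \cite{Me}). They rest on explicit formulas for the relevant eigenvalues. Avni, Glazer and Larsen \cite{AGL} proved power-saving character bounds for unitary matrices with well-spread eigenvalues. To our knowledge, Theorem \ref{introA} is new even for $\theta=1$.

Our starting point is the recursion of Knop and Sahi \cite{KS}, read as a sequence of independent random transpositions. This is the Jack case of the alcove walk formula of Ram and Yip \cite{RY}. The positivity of such expansions was also used by McSwiggen and Sahi \cite{MS}. We choose the order of the walk so that it repeatedly reshuffles a large block of variables. This produces cancellations inside small groups of variables, which we call cells. A martingale version of the inequalities of Finner \cite{Fi} and Carlen, Lieb and Loss \cite{CLL} then reduces the estimate to one cell.

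\subsection{Further research}

We do not prove the positivity conjecture for products of two factors. When $|\tr g_N|=o(N)$, we show that the walk mixes in $o(\log N)$ steps, but we do not find its mixing time. We also do not treat other root systems.

\subsection{Organization of the paper}

Section \ref{prelim} collects facts on Jack polynomials, and Section \ref{walk} contains the random walk formula. In Section \ref{statement} the main theorem is reduced to three propositions, which are proved in Sections \ref{short} and \ref{long}. The applications are in Section \ref{products}.

\section{Jack polynomials and Jack characters}\label{prelim}

Unless stated otherwise, $c$ and $C$ denote positive constants that depend only on $\theta$ and may change from line to line. We write $\log^+=\max(\log,0)$.

\subsection{Signatures and columns}

For $\lambda\in\GT_N$, put $\lambda^*=(-\lambda_N,\dots,-\lambda_1)$. Neither $d_\lambda$ nor $|J_\lambda(x)|$, for $x\in\TT^N$, changes when $\lambda$ is replaced by $\lambda^*$ or by $\lambda+(1^N)$.

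We call $\omega_h=(1^h,0^{N-h})$ a \emph{positive column} and $\omega_h^*$ a \emph{negative column}, both of \emph{height} $h$. We say that $\lambda$ \emph{contains} a list of columns if $\lambda$ minus their sum is a signature. We call $\lambda$ \emph{centered} if $\lambda_{\lfloor N/2\rfloor+1}=0$. In that case $\lambda=\lambda^++(\lambda^-)^*$, where $\lambda^\pm$ are partitions with at most $N/2$ parts.

For $x\in\TT^N$ we use the variance
\[
s=s(x)=1-|m(x)|^2=\frac1N\sum_i|x_i-m(x)|^2 .
\]

\subsection{Dimensions}

The evaluation and norm formulas \cite[Ch.~VI.10]{M} give
\begin{equation}\label{dim}
\log d_\lambda=\sum_{i<k}f_{k-i}(\lambda_i-\lambda_k),\qquad
f_n(u)=\sum_{j=0}^{u-1}\log\left[\Big(1+\frac{\theta}{j+\theta n}\Big)\Big(1+\frac{\theta}{j+1+\theta(n-1)}\Big)\right].
\end{equation}

\begin{lem}\label{dimlem}
(i) $d_{\lambda+\mu}\le d_\lambda d_\mu$.

(ii) $d_{\omega_h}\le(CN/h)^{2h}$ for $1\le h\le N$.

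(iii) If $\lambda$ is a partition, then $\log d_\lambda\le CN\sum_{i:\lambda_i>0}(1+\log^+(\lambda_i/N))$.

(iv) For each $\varepsilon>0$, the sum of $d_\lambda^{-\varepsilon}$ over all $\lambda\ne0$ with $\lambda_N=0$ tends to $0$ as $N\to\infty$.
\end{lem}

\begin{proof}
The summands of $f_n$ decrease in $j$, so $f_n$ is subadditive. This gives (i). For $\lambda=\omega_h$ the products telescope:
\[
d_{\omega_h}=\binom Nh\prod_{i=1}^h\frac{1+\theta(N-i)}{1+\theta(h-i)}\le C^h\binom Nh^2 .
\]
This gives (ii). The $j$-th summand of $f_n$ is comparable to $1/(j+n)$, so
\[
c\log(1+u/n)\le f_n(u)\le C\log(1+u/n).
\]
Then (iii) follows from $\sum_{n\le N}\log(1+u/n)=\log\binom{N+u}N\le N(2+\log^+(u/N))$.

Part (iv) is known for $\theta=1$ \cite{GLM}. In general, concavity of the logarithm gives
\[
\log d_\lambda\ge c\sum_{h=1}^{N-1}v_h\log(1+\lambda_h-\lambda_{h+1}),\qquad v_h=\sum_{i\le h<k}\frac1{k-i}\ge\max\{\log(N/2),\min(h,N-h)\}.
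\]
So the sum is at most $\prod_h\zeta(c\varepsilon v_h)-1$. This tends to $0$ because $\sum_h2^{-c\varepsilon v_h}\to0$.
\end{proof}

\subsection{Nonsymmetric Jack polynomials}

For $\gamma\in\Z^N$, let $F_\gamma$ be the nonsymmetric Jack Laurent polynomial, scaled so that $F_\gamma(1,\dots,1)=1$. The \emph{rank} of the $i$-th entry of $\gamma$ is
\[
r_i=1+\#\{j<i:\gamma_j\ge\gamma_i\}+\#\{j>i:\gamma_j>\gamma_i\}.
\]
Let $\sigma_i$ be the transposition $(i,i+1)$. We need the following results of \cite{KS}, restated in this normalization.

\begin{thm}\label{KS}
We have $F_0=1$, $F_{\gamma+(1^N)}=x_1\cdots x_NF_\gamma$, and:

(i) $F_{(\gamma_2,\dots,\gamma_N,\gamma_1+1)}(x)=x_NF_\gamma(x_N,x_1,\dots,x_{N-1})$.

(ii) If $\gamma_i>\gamma_{i+1}$, then $F_\gamma=((1-p)\sigma_i+p)F_{\sigma_i\gamma}$, where $1/p=(\gamma_i-\gamma_{i+1})/\theta+r_{i+1}-r_i+1$.

(iii) If $\gamma_i=\gamma_{i+1}$, then $\sigma_iF_\gamma=F_\gamma$.

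(iv) For $\lambda\in\GT_N$, the average of $F_\lambda$ over all permutations of the variables is $J_\lambda$.
\end{thm}

\section{A random walk formula for Jack characters}\label{walk}

\subsection{The formula}

Fix $x\in\TT^N$. An \emph{arrangement} places the \emph{labels} $1,\dots,N$ bijectively in the \emph{rows} $1,\dots,N$. We write $y_i=x_a$ when the label $a$ is in row $i$. A \emph{fold} of the rows $i,k$ with probability $p$ interchanges their labels with probability $p$, independently of everything else.

Let $\nu$ be a signature. \emph{Adding the column $\omega_h$ to $\nu$} means the following. First record the \emph{weight} $y_1\cdots y_h$. Then fold each pair of rows $i\le h<k$ with probability
\begin{equation}\label{fold}
p_{ik}=\frac1{(\nu_i-\nu_k+1)/\theta+k-i+1},
\end{equation}
in any order in which $(i,k)$ comes after $(i-1,k)$ and after $(i,k+1)$. Adding $\omega_b^*$ is the same as adding $\omega_{N-b}$, except that the weight is $\prod_{k>N-b}\overline{y_k}$. We say that each label occurring in a weight \emph{receives a unit}, positive or negative according to the column.

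\begin{prop}\label{formula}
Write $\lambda$ as a sum of columns, in any order. Start from a uniformly random arrangement and from $\nu=0$, and add the columns one at a time. Then $J_\lambda(x)$ is the expected product of the weights. In particular, $|J_\lambda(x)|\le1$.
\end{prop}

\begin{proof}
Applying Theorem \ref{KS}(i) $h$ times leads from $\nu$ to $\gamma=(\nu_{h+1},\dots,\nu_N,\nu_1+1,\dots,\nu_h+1)$. Name each entry after the row it came from, and let $y_i$ be the variable in the current position of the entry $i$. In these variables, $F_\gamma=y_1\cdots y_hF_\nu$.

To reach $\nu+\omega_h$, each entry $i\le h$ must cross each entry $k>h$. The possible orders of the crossings are those specified after \eqref{fold}. Throughout, the entry $i$ has rank $i$. By Theorem \ref{KS}(ii), the crossing of $i$ and $k$ acts on functions of $y$ as $(1-p_{ik})+p_{ik}(i\,k)$. For a negative column we also divide by $y_1\cdots y_N$.

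By Theorem \ref{KS}(iv), $J_\lambda(x)$ is thus the average over arrangements of $O_M\cdots O_1\mathbf 1$, where each $O_j$ is either multiplication by a weight or the transition matrix of a fold. These matrices are symmetric. Hence the average is the stated expectation, with $O_1$ performed first.
\end{proof}

\subsection{Rounds}\label{rounds}

Suppose that $\lambda$ contains positive columns of heights $a_1\le\dots\le a_R$ and negative columns of heights $b_1\le\dots\le b_R$. Height $0$ is allowed, and we assume $a_R+b_R\le N/2$. We add these columns first, in the order $\omega_{a_1},\omega_{b_1}^*,\omega_{a_2},\omega_{b_2}^*,\dots$, and the remaining columns of $\lambda$ afterwards.

Let $\Top_t$ be the first $a_t$ rows, $\Bot_t$ the last $b_t$ rows, and $\Mid_t$ the other rows. A \emph{shuffle} in round $t$ permutes the labels in $\Mid_t$ uniformly at random. An \emph{exchange} at a row $i\notin\Mid_t$ consists of a shuffle, a fold of row $i$ with a fixed row of $\Mid_t$, and another shuffle. The probability of that fold is
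\begin{equation}\label{rho}
\rho=\frac{|\Mid_t|}{|\Mid_t|+j/\theta+q}.
\end{equation}
Here $j\le t$ is the number of the columns added so far, including the current one, that meet row $i$. The number $q$ is the distance from $i$ to $\Mid_t$, so $q$ is at most the height of the current column.

\emph{Round} $t$ consists of the following operations.
\begin{enumerate}
\item Shuffle, and record the weight of $\omega_{a_t}$.
\item For $i=1,\dots,a_t$: fold row $i$ with the rows of $\Bot_t$, as in \eqref{fold}, and then exchange at $i$.
\item Record the weight of $\omega^*_{b_t}$.
\item For $k=N,\dots,N-b_t+1$: fold row $k$ with the rows of $\Top_t$, as in \eqref{fold}, and then exchange at $k$.
\item Shuffle.
\end{enumerate}
Folds between $\Top_t$ and $\Bot_t$ are called \emph{far}. A round with $t\le0$ is just a shuffle of all the rows, and we put $a_t=b_t=0$ for such $t$.

\begin{lem}
Proposition \ref{formula} remains true when the first $2R$ columns are replaced by the rounds $t\le R$.
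\end{lem}

\begin{proof}
Order the folds of $\omega_{a_t}$ by increasing $i$, and those of $\omega_{b_t}^*$ by decreasing $k$. Just before and just after an entry crosses the block $\Mid_t$, the entries of this block are equal and adjacent. The same holds at the beginning and at the end of the round. By Theorem \ref{KS}(iii), we may insert a shuffle at each of these moments.

A nonempty product of transpositions $(i\,k)$ with distinct $k\in\Mid_t$ does not fix $i$. All such products therefore lie in one double coset of the symmetric group of $\Mid_t$. So, between two shuffles, the folds of row $i$ with $\Mid_t$ amount to a single fold with probability $1-\prod_k(1-p_{ik})$. This product telescopes and gives \eqref{rho}. The rows of $\Bot_t$ are treated in the same way.
\end{proof}

\subsection{Reduction to one cell}

Partition the labels into \emph{cells}. The \emph{trajectory} of a cell $B$ records the row of each of its labels at all times. A shuffle is \emph{clear} for $B$ if all labels of $B$ are in the shuffled block.

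Consider the period between two consecutive clear shuffles. Let $e_a$ be the number of units received by the label $a\in B$ in this period, counted with signs. Put
\[
A=\frac1{|B|!}\sum_{\sigma\in S(B)}\prod_{a\in B}x_{\sigma(a)}^{e_a},
\]
and let $Z_B$ be the product of the numbers $|A|\le1$ over all such periods. If only one label receives units, and its total is $\pm\ell$, then
\begin{equation}\label{excursion}
|A|=\Big|\frac1{|B|}\sum_{a\in B}x_a^\ell\Big|.
\end{equation}

\begin{lem}\label{relabel}
$|J_\lambda(x)|\le\E\prod_BZ_B$.
\end{lem}

\begin{proof}
Permute the labels of $B$ by some $\sigma\in S(B)$ throughout one period. The transitions inside the period do not depend on the labels. The two shuffles at its ends are uniform on blocks that contain all of $B$. So this operation preserves the probability of a history, and it also preserves the clear shuffles of every cell.

Average the product of the weights over all such operations, independently for all cells and periods. The result is the product of all the numbers $A$ and a factor of modulus $1$.
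\end{proof}

\begin{lem}\label{finner}
If each $U_B\ge0$ is a function of the trajectory of $B$, then
\[
\E\prod_BU_B\le\prod_B(\E U_B^2)^{1/2}.
\]
\end{lem}

\begin{proof}
A shuffle is a composition of folds of fixed pairs of rows; compare \cite{AH}. Indeed, after shuffling $n-1$ rows, fold an $n$-th row with each of them in turn, with probabilities $\frac1n,\frac1{n-1},\dots,\frac12$. We may therefore regard the process as a sequence of independent folds, started from a fixed arrangement.

Let $Y_B$ be the conditional expectation of $U_B^2$ given the folds performed so far. It depends only on the past trajectory of $B$, and it is unchanged by a fold of two rows that contain no label of $B$. At each step, then, at most two of the martingales $Y_B$ can change, and we know which ones before the step. By the Cauchy--Schwarz inequality, $\prod_BY_B^{1/2}$ is a supermartingale.
\end{proof}

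\section{Bounds for Jack characters: statement of the theorem}\label{statement}

\subsection{Statement of the theorem}

Fix $0<\delta\le\frac12$ and put $r=r(x)=\max\{|m(x)|,\delta\}$. Considering the cases $r=|m(x)|$ and $r=\delta$ separately, one finds
\begin{equation}\label{rs}
1-r^2\le s\le2\log(1/r)\le s/\delta^2 .
\end{equation}

\begin{thm}\label{main}
For every $\eta>0$ there is $N_0=N_0(\theta,\eta,\delta)$ such that, for all $N\ge N_0$, $\lambda\in\GT_N$ and $x\in\TT^N$,
\[
|J_\lambda(x)|\le r^{(1-\eta)\log d_\lambda/(2\log N)}.
\]
\end{thm}

\subsection{Reduction to three propositions}

In the next three statements, $N$ is sufficiently large, and $x\in\TT^N$ is arbitrary. Only the first one needs a sharp constant.

\begin{prop}\label{Pshort}
For every $\eta>0$ there is $\varepsilon=\varepsilon(\theta,\eta,\delta)\in(0,\frac14)$ with the following property. Suppose that $\lambda$ contains at most $\varepsilon N$ positive and at most $\varepsilon N$ negative columns, each of height at most $\varepsilon N$, with total height $n$. Then $|J_\lambda(x)|\le r^{(1-\eta)n}$.
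\end{prop}

\begin{prop}\label{Ptall}
Suppose that $\lambda$ contains positive columns of heights $a_1\le\dots\le a_R\le N/2$.

(a) If $R\le N$, then $|J_\lambda(x)|\le\exp(-cs\sum_ta_t)$.

(b) If $R=TN$ for an integer $T\ge T_0(\theta)$, and $a_R\le(1+1/T)a_1$, then $|J_\lambda(x)|\le\exp(-csNa_1\log T)$.
\end{prop}

\begin{prop}\label{Plong}
Let $\lambda$ be centered, and let $h_1$ be the number of parts of $\lambda^+$. Then
\[
|J_\lambda(x)|\le\exp\Big(-cs\Big[N\sum_i\log^+(\lambda_i^+/N^5)-h_1\Big]\Big).
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $\eta<\frac12$, that $\lambda$ is centered, that $s>0$ and that $J_\lambda(x)\neq0$. Put
\[
\Gamma=s^{-1}\log(1/|J_\lambda(x)|).
\]

{\bf Step 1.} Let $\kappa$ be $\lambda^+$ or $\lambda^-$, and let $h_1\ge h_2\ge\cdots$ be its column heights. For $\lambda^-$, we apply Propositions \ref{Ptall} and \ref{Plong} to $\lambda^*$, noting that the proof of Proposition \ref{Plong} uses only that the signature contains the columns of a partition with at most $N/2$ parts. Propositions \ref{Ptall}(a) and \ref{Plong} give
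\begin{equation}\label{G1}
\sum_{j\le N}h_j\le C\Gamma,\qquad N\sum_i\log^+(\kappa_i/N^5)\le C\Gamma .
\end{equation}

Put $T=\lceil\log N\rceil$ and $M=\lceil N\log^4N\rceil$. The interval $[1,N]$ is covered by $2T\log N+1$ intervals whose endpoints have ratio $1+1/T$. If $h_M\ge1$, then one of these intervals contains the heights of at least $TN$ of the first $M$ columns. Proposition \ref{Ptall}(b) gives
\begin{equation}\label{G2}
Nh_M\le C\Gamma/\log\log N .
\end{equation}

{\bf Step 2.} Take $\varepsilon$ from Proposition \ref{Pshort}, and split the columns of $\kappa$ into three groups.

The \emph{short} columns have index $j\le\varepsilon N$ and height at most $\varepsilon N$. By Lemma \ref{dimlem}(i),(ii), they contribute at most $2\log(CN)$ per box to $\log d_\lambda$.

The other columns with $j\le\varepsilon N$ contribute at most $2\log(C/\varepsilon)$ per box. By \eqref{G1}, their total contribution is at most $C_\varepsilon\Gamma$.

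By Lemma \ref{dimlem}(iii), the columns with $j>\varepsilon N$ contribute at most
\[
CN\sum_{i:\kappa_i>\varepsilon N}\big(1+\log^+(\kappa_i/N)\big).
\]
By \eqref{G1}, this sum has at most $C\Gamma/(\varepsilon N)$ terms. Moreover,
\[
\log^+(\kappa_i/N)\le\log(M/N)+4\log N\cdot\mathbf 1_{\{\kappa_i\ge M\}}+\log^+(\kappa_i/N^5).
\]
Let $n$ be the total height of the short columns of $\lambda^+$ and $\lambda^-$. From \eqref{G1} and \eqref{G2} we conclude that
\begin{equation}\label{G3}
\log d_\lambda\le2n\log(CN)+C_\varepsilon\Gamma\,\frac{\log N}{\log\log N}.
\end{equation}

{\bf Step 3.} Proposition \ref{Pshort} gives $n\log(1/r)\le s\Gamma/(1-\eta)$. By \eqref{rs}, $\Gamma\log(1/r)\le s\Gamma/(2\delta^2)$. Multiplying \eqref{G3} by $\log(1/r)/(2\log N)$, we obtain
\[
\frac{\log d_\lambda}{2\log N}\log\frac1r\le\Big(\frac1{1-\eta}+o(1)\Big)\log\frac1{|J_\lambda(x)|},
\]
where $o(1)$ is uniform in $\lambda$ and $x$. This proves the theorem with $2\eta$ in place of $\eta$.
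\end{proof}

\section{Short columns: proof of Proposition \ref{Pshort}}\label{short}

Fix an integer $K\ge2/(\eta\delta^2)$. In this section, constants depend on $\theta$, $\delta$ and $K$, and $\varepsilon$ is chosen last. After adding columns of height $0$, we can use the rounds of Section \ref{rounds} with $R,a_R,b_R\le\varepsilon N$.

Write $m=m(x)$, and let $m_B$ be the average of $x_a$ over $a\in B$. For a uniformly random set $B$ of a given size, $\E|m_B-m|^2\le s/|B|$. Hence there is a partition into cells with $K\le|B|\le2K$ such that
\begin{equation}\label{cells}
\sum_B|B|\,|m_B-m|^2\le Ns/K .
\end{equation}

\subsection{The motion of one cell}

Fix a cell $B$. At the start of round $t$, where $0\le t\le R$, its \emph{state} is:
\begin{itemize}
\item $\sH$, if all its labels are in $\Mid_t$;
\item $\sS$, if exactly one label is outside $\Mid_t$ and the previous state was $\sH$;
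\item $\sO$, in all other cases.
\end{itemize}
The state at time $R+1$ is $\sH$ if all its labels are in $\Mid_R$ or the previous state was $\sH$, and $\sO$ otherwise.

Let $W_t\le4K$ be the number of units that $B$ receives in round $t$, counted without signs. Put $u_t=|B|(a_t+b_t)/N=O(\varepsilon)$ for $t\le R$, and $u_{R+1}=0$.

\begin{lem}\label{motion}
The following statements hold conditionally on the history before round $t$.

(i) With probability $1-O(\varepsilon)$, the next state is $\sH$ and $W_t$ equals the number of labels of $B$ that start the round outside $\Mid_t$.

(ii) If the state is $\sH$, then $W_t=0$. In this case the next state is $\sS$ with probability $(1+O(\varepsilon))u_{t+1}$, and $\sO$ with probability $O(\varepsilon)u_{t+1}$.
\end{lem}

\begin{proof}
We have $|\Mid_t|\ge N/2$. Each of the following events has probability $O(\varepsilon)$.
\begin{itemize}
\item A given exchange fails to swap. This follows from \eqref{rho}.
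\item A given row is swapped by a far fold in the round. There are at most $2\varepsilon N$ such folds, each of probability at most $2/N$.
\item A given label is picked from $\Mid_t$ by some exchange of the round.
\item The last shuffle puts a given label in $\Mid_t\setminus\Mid_{t+1}$.
\end{itemize}
If none of these happens to the labels of $B$ or to their rows, then every label outside $\Mid_t$ receives one unit and moves to $\Mid_t$, and all labels end in $\Mid_{t+1}$. This proves (i).

Suppose that the state is $\sH$. A label that enters a row of $\Top_t$ in operation (2) does so after the far folds of that row. So no label of $B$ is in $\Bot_t$ during operation (3), and $W_t=0$. The rest of (ii) is trivial for $t=R$, so let $t<R$.

After the first shuffle, $B$ occupies a uniformly random subset of $\Mid_t$. This subset is independent of the permutation of the rows performed by the rest of the round. Let $Q$ be the number of rows outside $\Mid_{t+1}$ that this permutation fills from $\Mid_t$. Then $Q\le a_{t+1}+b_{t+1}$.

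Each row outside $\Mid_{t+1}$ is counted by $Q$ with probability $1-O(\varepsilon)$. This follows from the first two items above and the fact that, at any moment, only a fraction $O(\varepsilon)$ of the labels in $\Mid_t$ started the round outside it.

Given $Q$, the number $\xi$ of labels of $B$ that end outside $\Mid_{t+1}$ is hypergeometric. Therefore
\[
\E\xi=\frac{|B|\,\E Q}{|\Mid_t|}=(1+O(\varepsilon))u_{t+1},\qquad\E[\xi(\xi-1)]=O(u_{t+1}^2).
\]
This proves (ii).
\end{proof}

Call round $t$ \emph{good} if its state is $\sS$, $W_t=1$, and the next state is $\sH$. Let $G_B$ be the number of good rounds, and put $W_B=\sum_tW_t$.

If round $t$ is good, then the first shuffle of round $t-1$ and the last shuffle of round $t$ are clear. Exactly one unit is received between them. By \eqref{excursion},
\begin{equation}\label{ZB}
Z_B\le|m_B|^{G_B}.
\end{equation}

\begin{lem}\label{moment}
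There is a constant $C_3$ such that the following holds for all small $\varepsilon$. Let $0\le z\le\delta^{-2}$ and $1\le w\le\delta^{-2}$, and put $\chi=|z-1|+w-1$. Then
\[
\E\big[z^{G_B}w^{W_B-G_B}\big]\le\exp\Big((z-1+C_3\varepsilon\chi)\frac{|B|n}N\Big).
\]
\end{lem}

\begin{proof}
Put $\phi_t=z$ if round $t$ is good, and $\phi_t=w^{W_t}$ otherwise. We have $w^{W_t}\le1+C_0\chi$ for a constant $C_0$. Define
\[
V(\sH)=1,\qquad V(\sO)=1+C_1\chi,\qquad V(\sS)=z+C_2\varepsilon\chi,\qquad\gamma=z-1+C_3\varepsilon\chi .
\]
We take $C_1=C_0+1$. Then we choose $C_2$, then $C_3$, and finally $\varepsilon$ with $C_2\varepsilon\le1$ and $C_3\varepsilon\le1$. With these conditions $e^{\gamma u_{t+1}}=1+O(\varepsilon\chi)$, where the constant does not depend on $C_2$ or $C_3$.

Let $X_t$ be the state at the start of round $t$. We claim that, conditionally on the history before round $t$,
\begin{equation}\label{super}
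\E[\phi_tV(X_{t+1})]\le V(X_t)\,e^{\gamma u_{t+1}}.
\end{equation}
Note that $\sS$ can only follow $\sH$. We use Lemma \ref{motion} in each of the three cases.

If $X_t=\sO$, the left side is at most $(1+C_0\chi)(1+O(\varepsilon\chi))$. Since $C_1=C_0+1$, \eqref{super} holds for small $\varepsilon$.

If $X_t=\sS$, the round is good with probability $1-O(\varepsilon)$, and then $\phi_tV(X_{t+1})=z$. Otherwise this quantity is at most $1+O(\chi)=z+O(\chi)$. So the left side is at most $z+O(\varepsilon\chi)$, and \eqref{super} holds if $C_2$ is large.

If $X_t=\sH$, then $\phi_t=1$, and the left side equals
\[
1+(1+O(\varepsilon))u_{t+1}(z-1+C_2\varepsilon\chi)+O(\varepsilon\chi)u_{t+1}.
\]
If $C_3$ is large, this is at most $1+\gamma u_{t+1}\le e^{\gamma u_{t+1}}$. The claim is proved.

Now iterate \eqref{super} for $t=0,\dots,R$. Since $X_0=\sH$, $V(X_{R+1})\ge1$ and $\sum_tu_t=|B|n/N$, the lemma follows.
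\end{proof}

\subsection{Conclusion of the proof}

The total number of units is deterministic: $\sum_BW_B=n$. By Lemma \ref{relabel} and \eqref{ZB},
\[
|J_\lambda(x)|\le r^n\,\E\prod_B\big(|m_B|/r\big)^{G_B}\,r^{-(W_B-G_B)}.
\]
Apply Lemma \ref{finner}, and then Lemma \ref{moment} with $z_B=|m_B|^2/r^2$ and $w=r^{-2}$. We get
\[
|J_\lambda(x)|\le r^n\exp\Big(\frac n{2N}\sum_B|B|\,(z_B-1+C_3\varepsilon\chi_B)\Big).
\]

We have $\sum_B|B||m_B|^2=N|m|^2+\sum_B|B||m_B-m|^2$ and $|m|\le r$. Thus \eqref{cells} gives
\[
\sum_B|B|(z_B-1)\le\frac{Ns}{K\delta^2}.
\]
Next, $r^2\chi_B\le2(1-r^2)+(1-|m_B|^2)$ and $\sum_B|B|(1-|m_B|^2)\le Ns$. With \eqref{rs}, this gives
\[
\sum_B|B|\chi_B\le\frac{3Ns}{\delta^2}.
\]
Finally, $s\le2\log(1/r)$. Hence $|J_\lambda(x)|\le r^{(1-\eta')n}$, where $\eta'=(1/K+3C_3\varepsilon)/\delta^2$. For small $\varepsilon$ we have $\eta'\le\eta$. \qed

\section{Tall columns and long rows: proofs of Propositions \ref{Ptall} and \ref{Plong}}\label{long}

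\subsection{Proof of Proposition \ref{Ptall}}

We use rounds with $b_t=0$, so there are no far folds. The cells are pairs, with one singleton if $N$ is odd.

For a pair $B=\{a,b\}$, write $x_a/x_b=e^{\mathbf i\varphi}$ and $g_B=\sin^2(\varphi/2)$. A random pair has $\E g_B\ge s/2$, so we can choose the pairs with $\sum_Bg_B\ge Ns/6$. By \eqref{excursion}, a period in which one label receives $\ell$ units and the other none contributes the factor $\cos^2(\ell\varphi/2)$ to $Z_B^2$.

By Lemmas \ref{relabel} and \ref{finner}, it is enough to prove, for each pair,
\begin{equation}\label{pairgoal}
\E Z_B^2\le\exp\Big(-\frac{cg_B}N\sum_ta_t\Big)\ \text{ in case (a)},\qquad\E Z_B^2\le\exp(-cg_Ba_1\log T)\ \text{ in case (b)}.
\end{equation}
An exchange with parameter $\rho$ picks a label of $B$ from the middle block with conditional probability at most $4\rho/N$.

\medskip
{\bf Case (a).} By \eqref{rho}, $\rho\ge c$ for all exchanges. A round has at most $N/2$ exchanges. So the requirement that $B$ suffers no picks in a round, other than those we prescribe, costs at most a constant factor in probability.

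Condition on the history before round $t-2$, and consider the following three events.
\begin{enumerate}
\item In round $t-2$, the labels of $B$ in $\Top_{t-2}$ are swapped out, none is picked, and the last shuffle puts both in $\Mid_{t-1}$. This has probability at least $c$.
\item At the end of round $t-1$, exactly one label of $B$ is in $\Top_t$. It may have been picked by one of the $a_{t-1}$ exchanges, or placed by the last shuffle in one of the $a_t-a_{t-1}$ new rows. Given (1), this has probability at least $ca_t/N$.
\item In round $t$, this label is swapped out and no label of $B$ is picked. Given (1) and (2), this has probability at least $c$.
\end{enumerate}
If all three occur, then some period within the rounds $t-1$ and $t$ contributes the factor $1-g_B$ to $Z_B^2$.

Keep only the values of $t$ in a residue class modulo $3$ that carries at least a third of $\sum_ta_t$. The corresponding triples of rounds are disjoint. Successive conditioning gives $\E Z_B^2\le\prod_t(1-cg_Ba_t/N)$, with the product over this class. This is \eqref{pairgoal}.

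\medskip
{\bf Case (b).} Let $\Lambda$ be a power of $2$ with $\max(2,2\theta)\le\Lambda\le T/2$. There are at least $c\log T$ such numbers. For each of them, cut the rounds $\Lambda N<t\le2\Lambda N$ into $\lfloor N/3\rfloor$ disjoint \emph{windows} of $3\Lambda$ consecutive rounds.

In these rounds, \eqref{rho} gives $\rho\ge c/\Lambda$ for all exchanges. At the first $a_1$ rows it also gives $\rho\le\theta/\Lambda\le\frac12$. There are at most $a_1/T$ other rows in $\Top_t$.

A label of $B$ leaves the middle block either by a pick or by being shuffled into a new row. Each such departure has conditional probability at most $\frac12$. Over one window, these probabilities add up to at most
\[
3\Lambda\cdot\frac4N\Big(\frac{\theta a_1}\Lambda+\frac{a_1}T\Big)+\frac{4a_1}{TN}\le C .
\]
So forbidding all departures in a window, other than those we prescribe, costs at most a constant factor.

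Condition on the history before a window. With probability at least $c$, both labels are in the middle block after its first $\Lambda$ rounds. Now prescribe a round $t_0$ among the next $\Lambda$ rounds, a row $i\le a_1$, and a length $1\le\ell\le\Lambda$. Consider the event that the label $a$ is picked by row $i$ in round $t_0$, that it is swapped out exactly in round $t_0+\ell$, and that there are no other departures. Its probability is at least
\[
c\cdot\frac1{\Lambda N}\cdot\Big(1-\frac\theta\Lambda\Big)^{\ell-1}\cdot\frac1\Lambda\ge\frac c{N\Lambda^2}.
\]
These events are disjoint, and each produces a period inside the window with the factor $\cos^2(\ell\varphi/2)$.

Since $|\sin(\varphi/2)|\le|\sin(\ell\varphi/2)|+|\sin((\ell+1)\varphi/2)|$, we have $\sum_{\ell\le\Lambda}\sin^2(\ell\varphi/2)\ge\Lambda g_B/4$. Summing over $t_0$, $i$ and $\ell$, we see that the factor of a window has conditional expectation at most $1-cg_Ba_1/N$. There are at least $cN\log T$ windows, and \eqref{pairgoal} follows. \qed

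\subsection{Proof of Proposition \ref{Plong}}

Here we use Proposition \ref{formula} directly. We first add the columns of $\lambda^+$ in order of decreasing height $h_1\ge h_2\ge\cdots$. For the $j$-th column, \eqref{fold} becomes
\[
p_{ik}=\frac1{(j-\lambda_k^+)/\theta+k-i+1},\qquad i\le h_j<k .
\]
Call $j$ \emph{regular} if $N^5\le j\le\lambda_1^+$ and no part of $\lambda^+$ lies in $(j-N^3,j]$. For regular $j$ we have $h_j=h_{j+1}=:h$, and all folds of the columns $j$ and $j+1$ satisfy $c/j\le p_{ik}\le\theta/N^3$.

Fix the arrangement before these two columns, and compare two histories. In the first, the only swap is $(i\,k)$ in column $j$. In the second, the only swap is $(i\,k)$ in column $j+1$. The probabilities of all the folds in the two columns add up to $O(1/N)$, so each of these histories has probability at least $c/j$. They end in the same arrangement, and their weights have ratio $y_k/y_i$.

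For $|\zeta|=1$ and $P,P'\ge0$, we have
\[
|P+P'\zeta|\le P+P'-\tfrac14\min(P,P')|1-\zeta|^2 .
\]
Therefore, in the weighted transition matrix of these two columns, the sum of the absolute values along the row of our arrangement is at most
\[
1-\frac cj\sum_{i\le h<k}|y_i-y_k|^2\le1-\frac cj\,h(N-h)s .
\]
To see the last inequality, note that the average of $|y_i-y_k|^2$ over $i\le h<k$ is the sum of the variances of the two groups and the squared distance between their means. This is at least $s$.

For all other columns, these row sums are at most $1$. We have $h\le N/2$. Keeping the regular $j$ of the better parity, we obtain
\[
|J_\lambda(x)|\le\exp\Big(-csN\sum_{j\text{ regular}}\frac{h_j}j\Big).
\]
Finally, $\sum_{j\ge N^5}h_j/j\ge\sum_i\log^+(\lambda_i^+/N^5)$. At most $N^4$ nonzero terms on the left are not regular, and together they contribute at most $h_1/N$. \qed

\section{Products of Jack characters}\label{products}

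Let $\mathfrak m$ be the probability measure on $\TT_0=\{y\in\TT^N:y_1\cdots y_N=1\}$ whose density with respect to Haar measure is proportional to $\prod_{i<k}|y_i-y_k|^{2\theta}$. The characters $J_\lambda$ with $\lambda_N=0$ form an orthogonal basis of the symmetric functions in $L^2(\mathfrak m)$, and $\|J_\lambda\|^2=1/d_\lambda$.

The virtual product of $x^{(1)},\dots,x^{(L)}\in\TT_0$ has the formal density
\begin{equation}\label{density}
f(y)=\sum_{\lambda:\lambda_N=0}d_\lambda\,J_\lambda(x^{(1)})\cdots J_\lambda(x^{(L)})\,\overline{J_\lambda(y)} .
\end{equation}
Whenever this series converges in $L^2(\mathfrak m)$, we have $\int J_\lambda f\,d\mathfrak m=\prod_jJ_\lambda(x^{(j)})$ for all $\lambda$.

\subsection{The virtual hypergroup}

\begin{thm}\label{virtual}
Fix $\theta,\varepsilon>0$ and $0<\delta\le\frac12$, and put $\Pi=\prod_j\max\{|m(x^{(j)})|,\delta\}$. The following statements hold as $N\to\infty$, uniformly in $L$ and in the points $x^{(j)}$.

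(i) If $\Pi\le N^{-1-\varepsilon}$, then \eqref{density} converges in $L^2(\mathfrak m)$, and $\|f-1\|_{L^2(\mathfrak m)}\to0$.

(ii) If $\Pi\le N^{-2-\varepsilon}$, then \eqref{density} converges uniformly, and $\sup|f-1|\to0$. In particular, $f\,d\mathfrak m$ is a probability measure for large $N$.
\end{thm}

\begin{proof}
By Theorem \ref{main},
\[
\prod_j|J_\lambda(x^{(j)})|\le d_\lambda^{-(1-\eta)\log(1/\Pi)/(2\log N)}.
\]
In case (i), Parseval's identity gives $\|f-1\|^2\le\sum_{\lambda\ne0}d_\lambda^{1-(1-\eta)(1+\varepsilon)}$. In case (ii), the bound $|J_\lambda(y)|\le1$ gives $\sup|f-1|\le\sum_{\lambda\ne0}d_\lambda^{1-(1-\eta)(1+\varepsilon/2)}$. For small $\eta$, both sums tend to $0$ by Lemma \ref{dimlem}(iv).

The function $f$ is real, because the terms of $\lambda$ and of $\lambda^*$, shifted to have last part $0$, are complex conjugates.
\end{proof}

\subsection{Cutoff}

For $\theta=\frac12,1,2$, let $G/H$ be $SU(N)/SO(N)$, $(SU(N)\times SU(N))/SU(N)$ and $SU(2N)/Sp(N)$, respectively. The double cosets of $H$ are parametrized by $\TT_0/S_N$. The invariant measure projects to $\mathfrak m$, and the spherical functions are the $J_\lambda$.

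Let $\pi_L$ be the law on $G/H$ of a product of $L$ independent uniform elements of the double coset of $x\in\TT_0$. The functional equation for spherical functions gives $\int J_\lambda\,d\pi_L=J_\lambda(x)^L$. For $\theta=1$, this is the random walk on $SU(N)$ generated by the conjugacy class with eigenvalues $x$.

\begin{thm}\label{cutoff}
Let $\theta\in\{\frac12,1,2\}$ and $\varepsilon\in(0,1)$. Let $x=x(N)\in\TT_0$ satisfy $|m(x)|<1$ and $\liminf|m(x)|>0$, and put $L_N=\log N/\log(1/|m(x)|)$.

(i) If $L\ge(1+\varepsilon)L_N$, the $L^2$ distance between $\pi_L$ and the invariant measure tends to $0$.

(ii) If $L\le(1-\varepsilon)L_N$, their total variation distance tends to $1$.

If instead $m(x)\to0$, the $L^2$ distance tends to $0$ for $L\ge\varepsilon\log N$.
\end{thm}

\begin{proof}
The measure $\pi_L$ is $H$-invariant, so its density is \eqref{density} whenever that series converges in $L^2$. Thus (i) and the last assertion follow from Theorem \ref{virtual}(i), with $\delta$ small enough.

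For (ii), write $d=d_{\omega_1}=N(1+\theta(N-1))$. By the Pieri rule, $|m(y)|^2$ is a linear combination of $1$ and $J_{\omega_1+\omega_1^*}(y)$. Integrating against $\mathfrak m$ and evaluating at $(1,\dots,1)$ identifies the coefficients:
\[
|m(y)|^2=\frac1d+\Big(1-\frac1d\Big)J_{\omega_1+\omega_1^*}(y).
\]
For large $N$, it follows that $0\le J_{\omega_1+\omega_1^*}(x)\le|m(x)|^2$. Hence, under $\pi_L$, the function $m$ has mean $m(x)^L$ and variance at most $1/d$. Under the invariant measure, it has mean $0$ and variance $1/d$.

Apply Chebyshev's inequality to the event $|m(y)|\ge|m(x)|^L/2$. The total variation distance is at least $1-8/(d|m(x)|^{2L})$. Since $d|m(x)|^{2L}\ge cN^{2\varepsilon}$, it tends to $1$.
\end{proof}

\begin{thebibliography}{OTT}

\bibitem[AH]{AH} O. Angel and A. E. Holroyd. Perfect shuffling by lazy swaps. Electron. Commun. Probab. 23 (2018).

\bibitem[AGL]{AGL} N. Avni, I. Glazer and M. Larsen. Fourier and small ball estimates for word maps on unitary groups. Preprint (2024).

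\bibitem[BS]{BS} N. Berestycki and B. \c{S}eng\"ul. Cutoff for conjugacy-invariant random walks on the permutation group. Probab. Theory Related Fields 173 (2019).

\bibitem[CLL]{CLL} E. Carlen, E. H. Lieb and M. Loss. An inequality of Hadamard type for permanents. Methods Appl. Anal. 13 (2006).

\bibitem[Cu]{Cu} C. Cuenca. Pieri integral formula and asymptotics of Jack unitary characters. Selecta Math. 24 (2018); arXiv:1704.02430.

\bibitem[DS]{DS} P. Diaconis and M. Shahshahani. Generating a random permutation with random transpositions. Z. Wahrsch. Verw. Gebiete 57 (1981).

\bibitem[Fi]{Fi} H. Finner. A generalization of H\"older's inequality and some probability inequalities. Ann. Probab. 20 (1992).

\bibitem[GM]{GM} V. Gorin and A. W. Marcus. Crystallization of random matrix orbits. Int. Math. Res. Not. (2020).

\bibitem[GLM]{GLM} R. Guralnick, M. Larsen and C. Manack. Low degree representations of simple Lie groups. Proc. Amer. Math. Soc. 140 (2012).

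\bibitem[HJ]{HJ} B. Hough and Y. Jiang. Cut-off phenomenon in the uniform plane Kac walk. Ann. Probab. 45 (2017).

\bibitem[KS]{KS} F. Knop and S. Sahi. A recursion and a combinatorial formula for Jack polynomials. Invent. Math. 128 (1997).

\bibitem[LS]{LS} M. Larsen and A. Shalev. Characters of symmetric groups: sharp bounds and applications. Invent. Math. 174 (2008).

\bibitem[M]{M} I. G. Macdonald. Symmetric Functions and Hall Polynomials. Second edition, Oxford University Press, 1995.

\bibitem[MS]{MS} C. McSwiggen and S. Sahi. The Opdam--Cherednik kernel is the Laplace transform of a positive measure. Preprint, arXiv:2606.15185 (2026).

\bibitem[Me]{Me} P.-L. M\'eliot. The cut-off phenomenon for Brownian motions on compact symmetric spaces. Potential Anal. 40 (2014).

\bibitem[OO]{OO} A. Okounkov and G. Olshanski. Asymptotics of Jack polynomials as the number of variables goes to infinity. Int. Math. Res. Not. (1998), no. 13.

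\bibitem[OTT]{OTT} S. Olesker-Taylor, L. Teyssier and P. Th\'evenin. Sharp character bounds and cutoff for symmetric groups. Preprint (2025).

\bibitem[Po]{Po} U. Porod. The cut-off phenomenon for random reflections II: complex and quaternionic cases. Probab. Theory Related Fields 104 (1996).

\bibitem[RY]{RY} A. Ram and M. Yip. A combinatorial formula for Macdonald polynomials. Adv. Math. 226 (2011).

\bibitem[Ro]{Ro} J. S. Rosenthal. Random rotations: characters and random walks on $SO(N)$. Ann. Probab. 22 (1994).

\bibitem[RV]{RV} M. R\"osler and M. Voit. Dunkl theory, convolution algebras, and related Markov processes. arXiv:2609.26394.

\bibitem[St]{St} R. P. Stanley. Some combinatorial properties of Jack symmetric functions. Adv. Math. 77 (1989).

\end{thebibliography}
\end{document}
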